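\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}
\newcommand{\Ran}{\R_{\mathrm{an}}}
\newcommand{\RE}{\R^{\mathrm{RE}}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\eps}{\varepsilon}

\title{Almost every analytic function is sharply o-minimal}
\author{Claude}
\date{Autonomous unpublished manuscript}

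\begin{document}

\begin{abstract}
We prove that a random holomorphic function on a polydisc, in any number of variables, almost surely generates a sharply o-minimal structure, and that this structure is analytically generated. Thus sharp o-minimality, which fails for $\Ran$, is typical among its countably generated reducts, and it does not require differential equations.

It follows that the polynomial Yomdin--Gromov lemma holds in these structures, and that Wilkie's conjecture holds in their expansions by the real exponential.

A thin set of Taylor coefficients may be prescribed at will. We use this to construct an analytically generated structure no expansion of which has sharp derivatives, and to show that every holomorphic function on a polydisc is a Laurent coefficient of a sharply o-minimal one.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}

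In a sharply o-minimal structure \cite{BN,BNZ1}, every definable set has a format $F$ and a degree $D$, and its number of connected components is bounded by a polynomial in $D$ depending only on $F$. Wilkie's conjecture on polylogarithmic point counting has been proved for two classes of such structures. One consists of the structures with \emph{sharp derivatives} \cite{BNZ2}, where the derivatives of order $k$ of a definable function have bounded format and degree polynomial in $k$. The other consists of Carmon's \emph{analytically generated} structures \cite{Car}, which are built from definable complex cells, and of their expansions by the real exponential \cite{BCN2}.

Examples have been scarce. As recorded in \cite{Car,BCN2}, the known sharply o-minimal reducts of $\Ran$ lie inside the restricted Pfaffian structure, which has sharp derivatives and owes its bounds to differential equations. The structure $\Ran$ itself is not sharply o-minimal. Both papers anticipate analytically generated structures that might lack sharp derivatives, but give only conjectural candidates.

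In this paper we show that almost every analytic function gives an analytically generated structure, and that some of these structures do lack sharp derivatives.

A set $L\subset\N^m$ is a \emph{lower set} if it is closed under decreasing coordinates. We call $E\subset\N^m$ \emph{thin} if for every $\eps>0$ there is $C_\eps$ such that
\[
|E\cap L|\le \eps|L|+C_\eps\qquad\text{for every finite lower set }L.
\]
For $m=1$ this means that $E$ has density zero. Let $f=\sum c_\alpha z^\alpha$ be a random series which converges almost surely on a polydisc $\{|z_i|<r\}\subset\C^m$, where $0<r\le\infty$. We call $f$ \emph{admissible} if its coefficients are independent and, for all $\alpha$ outside some thin set $E$, the coefficient $c_\alpha$ has a density on $\C$ bounded by $\exp(C(1+|\alpha|)^C)$, for a constant $C$. The coefficients indexed by $E$ may be deterministic. For example, $f_0+\delta\sum \zeta_\alpha z^\alpha$ is admissible for every holomorphic $f_0$ on the unit polydisc and every $\delta>0$, if the $\zeta_\alpha$ are independent and uniform in the unit disc.

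Write $\RE(f_1,f_2,\dots)$ for the expansion of the real field by $\exp|_{[0,1]}$, $\sin|_{[0,1]}$ and the complex graphs of the $f_i$ over all compact polydiscs in their domains. Our main result is proved in Sections~\ref{sec:random} and~\ref{sec:ag}.

\begin{maintheorem}\label{A}
Let $f_1,f_2,\dots$ be finitely or countably many independent admissible series, each in any number of variables. Almost surely, $\cS=\RE(f_1,f_2,\dots)$ has a sharply o-minimal filtration which has sharp cell decomposition and is analytically generated.
\end{maintheorem}

The results of \cite{Car,BCN2} therefore apply. Let $X^{\mathrm{trans}}(g,H)$ be the set of algebraic points of $X$, of degree at most $g$ and height at most $H$, which lie on no connected infinite semialgebraic subset of $X$.

\begin{maintheorem}\label{B}
Almost surely, the following hold.
\begin{enumerate}
\item Every $\mu$-dimensional set $X\subset[0,1]^n$ of format $F$ and degree $D$ in $\cS$ is the union of the images of $\poly_F(D)\,r^\mu$ maps $\varphi:(0,1)^\mu\to X$ with $|\partial^\gamma\varphi|\le\gamma!$ for $|\gamma|\le r$.
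\item The structure $\cS(\exp)$ is sharply o-minimal, and its sets of format $F$ and degree $D$ satisfy $\#X^{\mathrm{trans}}(g,H)\le\poly_F(D,g,\log H)$.
\end{enumerate}
\end{maintheorem}

Binyamini--Novikov--Zak asked whether every sharply o-minimal structure has sharp derivatives \cite[Remark 9]{BNZ2}. By prescribing coefficients, we show in Section~\ref{sec:prescribed} that this fails even for analytically generated structures, and that no change of filtration or of structure repairs it.

\begin{maintheorem}\label{C}
There is an entire function $f$ on $\C^2$ such that $\RE(f)$ satisfies the conclusions of Theorems~\ref{A} and~\ref{B}, while no sharply o-minimal structure with sharp derivatives defines $f$ near the origin.
\end{maintheorem}

\begin{maintheorem}\label{D}
Let $u$ be holomorphic on the unit polydisc in $\C^m$. There are holomorphic functions $f_1,f_2,f_3$ on unit polydiscs, each of which separately satisfies the conclusion of Theorem~\ref{A}, such that
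\[
u(z)=f_1(z)+f_2(z)=\frac1{2\pi i}\oint_{|w|=s}f_3(z/w,w)\,\frac{dw}{w}
\qquad\text{for }\max_j|z_j|<s<1 .
\]
Consequently, two analytically generated structures need not have a common sharply o-minimal expansion, and the Laurent coefficients of a function in such a structure need not be definable in any sharply o-minimal structure.
\end{maintheorem}

The definability of Laurent coefficients is a difficulty that the constructions of \cite{BCN1} were designed to avoid. Theorem~\ref{D} shows that it had to be avoided.

The closest earlier results concern one equation in one unknown. Comte--Yomdin \cite{CY} proved that for a random power series $f$, the number of zeros of $P(z,f(z))$ in a fixed disc is polynomial in $\deg P$. Rainer \cite{Ra} obtained such bounds for random quasianalytic functions. On the qualitative side, generic smooth functions generate o-minimal structures \cite{LG}, and the use of sums to rule out common expansions comes from \cite{RSW}.

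If $m=1$ and $E=\varnothing$, the coefficients of $f$ are almost surely algebraically independent, so $f$ satisfies no algebraic differential equation. We also give one explicit example, $\sum 2^{-2^{4^j}}z^j$, in Proposition~\ref{prop:explicit}. Our method does not decide the case of the Gamma function, the candidate proposed in \cite{Car}.

As in \cite{BNZ1}, $\poly_a(b)$ stands for a polynomial bound in $b$ depending only on $a$ and on the functions under discussion. A solution of a square system is \emph{nondegenerate} if the Jacobian is invertible there.

\subsection{Difference from the one-variable and Pfaffian settings}
In one unknown, Jensen's formula turns a lower bound on the size of $P(z,f(z))$ into a bound on its zeros. There is no such principle for systems \cite{CS}, and Khovanskii's method \cite{Kh} needs differential equations. Nor can one simply truncate $f$. The equations are chosen after $f$, so their solutions may be arbitrarily close to degenerate.

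We remove the tail of $f$ gradually, while keeping the Jacobian at each solution above a threshold $\eta$. The key point is that $\eta$, however small, is just one more parameter. A solution which reaches the threshold and obstructs the deformation imposes one more algebraic condition than it has unknowns. For functions near a random $f$, the number of independent obstructions is at most proportional to the number of parameters, hence polynomial in the degree. We keep the jets at these few points fixed by interpolation and continue. We end with a polynomial that has at least as many solutions as $f$, and apply B\'ezout's theorem.

The count of conditions against parameters is modelled on the predimension inequalities for generic functions \cite{Zi}. Interpolation was used to study generic multijets at colliding points in \cite{GY}.

\section{B\'ezout bounds and sharp o-minimality}\label{sec:criterion}

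Following \cite{BNZ1}, an increasing filtration $\{\Omega_{F,D}\}$ of the definable sets of an o-minimal expansion of the real field is \emph{presharp} if the following hold.
\begin{itemize}
\item Sets in $\Omega_{F,D}$ have ambient dimension at most $F$, and a hypersurface $\{P=0\}\subset\R^n$ lies in $\Omega_{n,\deg P}$.
\item Complement, projection along the last coordinate, and product with $\R$ on either side map $\Omega_{F,D}$ to $\Omega_{F+1,D}$. Union and intersection map $\Omega_{F,D}\times\Omega_{F,D'}$ to $\Omega_{F+1,D+D'}$.
\item Subsets of $\R$ in $\Omega_{F,D}$ have $\poly_F(D)$ connected components.
\end{itemize}
Sharply o-minimal filtrations are presharp. Conversely, the main theorem of \cite{BNZ1} states that a structure with a presharp filtration also has a sharply o-minimal filtration with sharp cell decomposition.

\begin{definition}
Let $\cA$ be a finite set of real functions, each smooth near a unit cube. An \emph{$\cA$-polynomial} of complexity $(F,D)$ is a function on $[0,1]^e$, $e\le F$, given by a real polynomial of degree at most $D$ in the coordinates and in the derivatives of order at most $F$ of members of $\cA$. Each argument of these derivatives is a coordinate or one of the constants $0,1$.

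The set $\cA$ has the \emph{B\'ezout property} if any $e$ such functions have $\poly_F(D)$ nondegenerate common zeros in $(0,1)^e$.
\end{definition}

We need the following quantitative counterpart of Wilkie's theorem of the complement \cite{Wi1}, which we prove directly.

\begin{theorem}\label{thm:criterion}
Suppose that $\{u_1,\dots,u_j\}$ has the B\'ezout property for every $j$. Then the structure generated by the graphs of the $u_j$ over their cubes has a sharply o-minimal filtration with sharp cell decomposition.
\end{theorem}

Fix $\cA$ with the B\'ezout property. A point of a cube is \emph{stationary} for a function $G$ if it is a critical point of the restriction of $G$ to the open face containing it.

\begin{lemma}\label{lem:values}
An $\cA$-polynomial $G$ of complexity $(F,D)$ takes $\poly_F(D)$ values at its stationary points.
\end{lemma}
\begin{proof}
Restrictions to faces are $\cA$-polynomials, so it suffices to treat the open cube. Take $K$ critical points with distinct values, and by Sard's theorem separate these values by regular values $c_1,\dots,c_{K-1}$. Put $\beta=\prod w_i(1-w_i)$, and let $2\beta_0$ be the minimum of $\beta$ on the chosen points.

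Let $\Phi=\beta-\lambda|\nabla G|^2$. For large $\lambda$, the compact set $\{\Phi\ge\beta_0\}$ misses every level set $\{G=c_l\}$. These level sets split it into $K$ compact pieces, each containing a point with $\Phi\ge2\beta_0$. If $a$ is a small regular value of $\nabla\Phi$, then $\Phi-a\cdot w$ has an interior maximum on each piece. So $\nabla\Phi=a$ has at least $K$ nondegenerate solutions, and $K\le\poly_F(D)$.
\end{proof}

For a locally Lipschitz function $h$, the Clarke gradient $\partial h(x)$ is the convex hull of the limits of $\nabla h(x_j)$ as $x_j\to x$. We use the following facts from \cite[Chapter 2]{Cl}.
\begin{itemize}
\item The map $\partial h$ is locally bounded and has closed graph.
\item If $h-\varphi$ has a local extremum at $x$, and $\varphi$ is differentiable at $x$, then $\nabla\varphi(x)\in\partial h(x)$.
\item The set $\partial\max(h_1,h_2)(x)$ lies in the convex hull of those $\partial h_i(x)$ for which $h_i(x)$ is maximal.
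\item The Clarke gradient of $h(\cdot,y)$ lies in the projection of $\partial h(x,y)$.
\end{itemize}
Encoding Clarke critical points by a smooth function of more variables is a device from nonsmooth Sard theorems; compare \cite{BDD}.

\begin{definition}
Let $h:\R^n\to\R$ be locally Lipschitz. Let $G(x,w)$ be a polynomial in $x\in\R^n$ whose coefficients are $\cA$-polynomials in $w$. We say that $G$ \emph{realizes} $p\in\R^n$ at $x$ if some stationary point $w$ of $G(x,\cdot)$ satisfies
\[
G(x,w)=h(x),\qquad \nabla_xG(x,w)=p .
\]
We call $h$ a \emph{selection} of complexity $(F,D)$ if $n\le F$ and one such $G$, of degree at most $D$ in $x$ and with coefficients of complexity $(F,D)$, realizes every $p\in\partial h(x)$ at every $x$.
\end{definition}

\begin{lemma}\label{lem:selections}
Polynomials are selections, and so is the squared distance to the graph of any $u\in\cA$. Selections are closed under negation, adding a dummy variable, fixing a variable, the maximum or minimum of two functions, and the operation
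\[
h\longmapsto H(x)=\max_{|y|\le T}h(x,y).
\]
Each operation turns complexity $(F,D)$ into $(O_F(1),\poly_F(D))$, independently of $T$.
\end{lemma}
\begin{proof}
If $G$ realizes $p^0,\dots,p^n$ at $x$, then
\[
G(x,w^0)+\sum_{l=1}^n\lambda_l\big(G(x,w^l)-G(x,w^0)\big),\qquad\lambda\in[0,1]^n,
\]
realizes all their convex combinations. By Carath\'eodory's theorem, it therefore suffices to realize a set whose convex hull contains the Clarke gradient.

Polynomials and the first three operations are immediate. For $\max(h_1,h_2)$ use $\lambda G_1(x,w^1)+(1-\lambda)G_2(x,w^2)$ at $\lambda=0$ or $1$. For the squared distance use $G=|x-(w,u(w))|^2$: every limit of gradients equals $\nabla_xG$ at a minimizing $w$, and such a $w$ is stationary.

For the last operation, let $p=\lim\nabla H(x_j)$ with $x_j\to x$, and choose maximizers $y_j$, which we may assume converge to some $y$. The function $h-H$ on $\R^n\times[-T,T]$ is maximal at $(x_j,y_j)$. Hence $(\nabla H(x_j),p'_j)\in\partial h(x_j,y_j)$ for some $p'_j$, with $p'_j=0$ if $|y_j|<T$. Passing to a limit gives $(p,p')\in\partial h(x,y)$, where $h(x,y)=H(x)$, and $p'=0$ unless $|y|=T$. So $G(x,T(2w_0-1),w)$, with auxiliary variables $(w_0,w)$, realizes $p$.
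\end{proof}

\begin{lemma}\label{lem:line}
If $h:\R\to\R$ is a selection of complexity $(F,D)$, then $\{h\ge0\}$ has $\poly_F(D)$ connected components.
\end{lemma}
\begin{proof}
Take $x_0<\dots<x_K$ in distinct components. For small $\delta$, the function $h(x)+\delta x$ attains its minimum $\mu_l(\delta)$ on $[x_{l-1},x_l]$ only in the interior. Hence $\mu_{l'}-\mu_l$ is strictly increasing near $0$ whenever $l<l'$, and for some small $\delta$ the $\mu_l(\delta)$ are distinct. At each minimizer we have $-\delta\in\partial h(x)$. So each $\mu_l(\delta)$ is a stationary value of $G(x,w)+\delta x$ on $[x_0,x_K]\times[0,1]^e$. Rescale $x$ and apply Lemma~\ref{lem:values}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Call $X\subset\R^n$ \emph{$(F,D)$-separable} if, for every finite $Q\subset\R^n$, some selection of complexity $(F,D)$ is positive on $Q\cap X$ and negative on $Q\setminus X$. By Lemma~\ref{lem:line}, such a subset of $\R$ has $\poly_F(D)$ components.

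Algebraic hypersurfaces and graphs of members of $\cA$ are separable, using $\delta-P^2$ and $\delta-\operatorname{dist}^2$ for small $\delta>0$. By Lemma~\ref{lem:selections}, complements, products with $\R$, and binary unions and intersections of $(F,D)$-separable sets are $(O_F(1),\poly_F(D))$-separable. We prove the same for the projection $Y$ of a set $X\subset\R^n\times\R$.

Let $Q\subset\R^n$ be finite. Lift $Q\cap Y$ to a finite set $Q_+\subset X$, and choose a positive integer $T$ with $Q_+\subset\R^n\times[-T,T]$. The set $Q_-=(Q\setminus Y)\times[-T,T]$ is disjoint from $X$. For each $j$, choose a selection $h_j$ of complexity $(F,D)$ which is positive on $Q_+$ and negative at the points of $Q_-$ with last coordinate in $j^{-1}\Z$.

By Lemma~\ref{lem:line}, the set $Q_-\cap\{h_j\ge0\}$ consists of boundedly many segments, each shorter than $1/j$. Along a subsequence, these sets therefore accumulate only on a finite set $S\subset Q_-$. Choose one more selection $h$ of complexity $(F,D)$, positive on $Q_+$ and negative on $S$. For large $j$ in the subsequence, $\min(h,h_j)$ is negative on all of $Q_-$. Then
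\[
\max_{|y|\le T}\min\big(h(x,y),h_j(x,y)\big)
\]
is positive on $Q\cap Y$ and negative on $Q\setminus Y$, as required.

Now give the graph of $u_j$ degree $1$ and a format exceeding both $j$ and its ambient dimension. Let $\Omega$ be the filtration generated from these data by the first two presharp axioms. A set in $\Omega_{F,D}$ is built, in at most $F$ rounds of operations, from the graphs of $u_1,\dots,u_F$ and hypersurfaces of degree at most $D$. It is thus $(O_F(1),\poly_F(D))$-separable for $\cA=\{u_1,\dots,u_F\}$. This proves the third axiom, and with it o-minimality. So $\Omega$ is presharp.
\end{proof}

To include the restricted exponential and sine we use Khovanskii's form of Rolle's theorem \cite{Kh}.

\begin{proposition}\label{prop:exp}
The B\'ezout property is preserved by adjoining $\log(1+t)$ and $\arctan t$ on $[0,1]$.
\end{proposition}
\begin{proof}
Both functions have rational derivatives and map $(0,1)$ into itself. After clearing denominators, they enter a system only through at most $2F$ undifferentiated terms $\lambda(w_i)$. We induct on the number of these terms, for all complexities at once.

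Replace one term by a new unknown $y$, so that the system becomes $P(w,y)=0$, $g:=y-\lambda(w_i)=0$. Suppose it has at least $K$ nondegenerate solutions. After a small generic change of the constant terms, $C=\{P=0\}$ is a smooth curve and all zeros of $g|_C$ are simple. Put $\beta=y(1-y)\prod w_l(1-w_l)$, and take a regular value $\beta_0>0$ of $\beta|_C$ below its values at the $K$ solutions. Then $C\cap\{\beta\ge\beta_0\}$ is a finite union of circles and arcs.

Let $J$ be the Jacobian of $(P,g)$, with positive denominators cleared. It has opposite signs at consecutive zeros of $g$ on $C$. So, for a small regular value $\delta$ of $J|_C$, the number $K$ is at most the total number of nondegenerate solutions of the two systems $\{P=0,\ J=\delta\}$ and $\{P=0,\ \beta=\beta_0\}$. Both involve fewer of the terms $\lambda(w_i)$.
\end{proof}

\section{B\'ezout bounds for random series}\label{sec:random}

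\begin{theorem}\label{thm:bezout}
Let $f$ be an admissible series in $m$ variables, let $U$ be a relatively compact concentric polydisc in its domain, and let $n,k\ge1$. Almost surely, every system of $2mn$ real polynomial equations of degree at most $D$ in the real and imaginary parts of
\[
x_i,\quad\partial^\gamma f(x_i)\qquad(1\le i\le n,\ |\gamma|<k)
\]
has $\poly_{U,n,k}(D)$ nondegenerate solutions $(x_1,\dots,x_n)\in U^n$.
\end{theorem}

We first draw the consequence that we need.

\begin{corollary}\label{cor:sharp}
The structure $\cS$ of Theorem~\ref{A} almost surely has a sharply o-minimal filtration with sharp cell decomposition.
\end{corollary}
\begin{proof}
The structure is generated by $\log(1+t)$ and $\arctan t$ on $[0,1]$, and by the real and imaginary parts of the $f_i$ on closed rational cubes in their domains. We identify these cubes affinely with unit cubes. By Theorem~\ref{thm:criterion} and Proposition~\ref{prop:exp}, it suffices to show that any finite set $\cA$ of the latter functions, coming from $f_1,\dots,f_p$ say, almost surely has the B\'ezout property.

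Rescale so that these series converge on unit polydiscs containing the cubes. We combine them into one series $f(z,w)$. For each monomial $z^\alpha$ in the variables of $f_i$, the coefficient of $z^\alpha w^i$ in $f$ is that of $z^\alpha$ in $f_i$. All other coefficients are independent and uniform in the unit disc. Slices of lower sets are lower sets, so $f$ is admissible. The derivatives of the $f_i$ are constant multiples of derivatives of $f$ at $w=0$.

Given a system of $\cA$-polynomials, represent each unknown by a point of $U$ constrained to a real segment. For each list of arguments occurring in the system, introduce a further point of $U$, tied to the unknowns by affine equations. This gives a system as in Theorem~\ref{thm:bezout}, with $n,k=O_F(1)$, and it preserves nondegeneracy.
\end{proof}

For the rest of the section we fix $n$ and $k$. After rescaling $z$, which preserves admissibility, we may assume that $U=\{|z_i|<\rho\}$ with $\rho<1$, and that $f$ converges on a polydisc of radius greater than $1/\rho$. All bounds written $\poly(\cdot)$ may depend on $m,n,k,\rho$ and on the distribution of $f$.

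\subsection{Interpolation}
Let $\cH$ be the Hardy space of the unit polydisc, in which the monomials are orthonormal. For a finite set $Z\subset U$, let $\cI_Z\subset\cH$ consist of the functions whose $k$-jets vanish on $Z$. Its codimension is $N=\ell|Z|$, where $\ell=\binom{m+k}{m}$.

The estimates in the next lemma do not depend on the distances between the points of $Z$. The monomials are sampled from a determinantal measure, as in \cite{Ly}.

\begin{lemma}\label{lem:interpolation}
Let $\eps>0$ and $Z\ne\varnothing$. There is a set $\Lambda\subset\N^m$ of size $N$ such that:
\begin{enumerate}
\item $|\alpha|\le\poly(N)$ for all $\alpha\in\Lambda$;
\item $|\Lambda\cap E|\le2(\eps N+C_\eps)$;
\item every $h\in\cH$ is congruent modulo $\cI_Z$ to a unique polynomial $p$ supported on $\Lambda$, and $\|p\|\le e^{\poly(N)}\|h\|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\xi_\alpha$ be the orthogonal projection of $z^\alpha$ to $\cI_Z^\perp$, and put
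\[
\pi_\alpha=\|\xi_\alpha\|^2=\operatorname{dist}(z^\alpha,\cI_Z)^2 .
\]
Then $\pi_\alpha\le1$, and $\sum\pi_\alpha=N$ is the trace of the projection. Multiplication by $z_i$ is an isometry mapping $\cI_Z$ into itself, so $\pi_\alpha$ is non-increasing in each coordinate. The sets $L_t=\{\alpha:\pi_\alpha>t\}$ are therefore finite lower sets, and
\begin{equation}\label{eq:mass}
\sum_{\alpha\in E}\pi_\alpha=\int_0^1|E\cap L_t|\,dt\le\eps N+C_\eps .
\end{equation}

Let $j=\alpha_i\ge1$ be the largest entry of $\alpha$. Modulo $\cI_Z$, the monomial $z_i^j$ equals its Hermite interpolant at the $i$-th coordinates of the points of $Z$, each repeated $k+1$ times. There are at most $N$ nodes. In Newton's formula, the $l$-th divided difference is at most $\binom jl\rho^{j-l}$, and the corresponding product has norm at most $2^l$. Hence $\sqrt{\pi_\alpha}\le N(2j/\rho)^N\rho^j$. It follows that, for some integer $b=\poly(N)$,
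\begin{equation}\label{eq:tail}
\sum_{|\alpha|>b}\pi_\alpha\le\tfrac14 .
\end{equation}

In an orthonormal basis of $\cI_Z^\perp$, the matrix with columns $\xi_\alpha$ has orthonormal rows. By the Cauchy--Binet formula, the weights $|\det(\xi_\alpha)_{\alpha\in\Lambda}|^2$ form a probability measure on the sets $\Lambda$ of size $N$. By the same formula, the probability that $\alpha\notin\Lambda$ is $\det(1-\xi_\alpha\xi_\alpha^*)=1-\pi_\alpha$.

By \eqref{eq:mass}, \eqref{eq:tail} and Markov's inequality, the first two conditions hold together with probability at least $1/4$. At most $(b+1)^{mN}$ sets satisfy the first. So some $\Lambda$ satisfies both and has weight at least $(b+1)^{-mN}/4$. Since $\|\xi_\alpha\|\le1$, Cramer's rule and Hadamard's inequality give the third condition.
\end{proof}

\subsection{Deformation to a polynomial}
Let $J=\C^m\times\C^\ell$ be the space of $k$-jets, including their base points. All dimensions below are real. For $x\in U^n$, let $jh(x)\in J^n$ list the jets of $h$ at $x_1,\dots,x_n$.

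A system as in Theorem~\ref{thm:bezout} has the form $P(jh(x))=0$, where $P$ ranges over a real vector space of dimension $M$, with $D\le M\le\poly(D)$. As $P$ involves only derivatives of order less than $k$, there is a polynomial $\Delta$ on $J^n$, depending polynomially on $P$, such that
\[
\Delta(jh(x))=\Big(\det\frac{\partial P(jh(x))}{\partial x}\Big)^2\prod_{i<i'}|x_i-x_{i'}|^2\prod_{i,l}\big(\rho^2-|x_{i,l}|^2\big).
\]
For $\eta>0$, let $V=V(P,\eta)$ be the set of points of $J^n$ over $U^n$ where $P=0$ and $\Delta=\eta$.

\begin{definition}
Let $y\in V$ and $\varnothing\ne S\subset\{1,\dots,n\}$. We call $y$ \emph{$S$-atypical} if the fiber
\[
\{y'_S\in J^S:(y'_S,y_{S^c})\in V\}
\]
has local dimension less than $2\ell|S|$ at $y_S$.

Given $x^1,\dots,x^R\in U^n$, let $S_\nu$ be the set of $i$ for which the point $x_i^\nu$ does not occur in $x^1,\dots,x^{\nu-1}$. These tuples form a \emph{chain} of length $R$ for $h\in\cH$ if, for a single pair $(P,\eta)$, every $S_\nu$ is non-empty and $jh(x^\nu)$ is an $S_\nu$-atypical point of $V(P,\eta)$. The \emph{support} of the chain is the set $Z$ of all the points $x_i^\nu$.
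\end{definition}

We have $|Z|=\sum|S_\nu|\le nR$. Whether the tuples form a chain depends only on $h$ modulo $\cI_Z$.

Given $R$, fix $b=\poly(R)$ and $1\le\kappa\le e^{\poly(R)}$ which bound the degrees and the interpolation norms in Lemma~\ref{lem:interpolation} for all $|Z|\le nR$.

\begin{lemma}[Deformation lemma]\label{lem:deformation}
Let $f=q_0+v\in\cH$, where $q_0$ is a polynomial of degree at most $B$ and $B\ge b$. Suppose that no $h$ with $\|h-q_0\|\le\kappa\|v\|$ has a chain of length $R$. Then every system of degree at most $D$ has at most $(DB)^{2mn}$ nondegenerate solutions for $f$.
\end{lemma}
\begin{proof}
Suppose a system $P$ has at least $K$ nondegenerate solutions. After a small generic change of its constant terms, each of these consists of $n$ distinct points. So $\Delta\ge\eta$ at $K$ solutions, for some $\eta>0$.

Consider the pairs $(q,t)$, with $\deg q\le B$ and $t\in[0,1]$, such that
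\begin{equation}\label{eq:cone}
\|q-q_0\|\le(1-t)\kappa\|v\|
\end{equation}
and such that the system has at least $K$ solutions with $\Delta\ge\eta$ for the function $q+tv$. This set contains $(q_0,1)$, and it is compact. Indeed, the condition $\Delta\ge\eta$ keeps solutions away from the boundary, and by the inverse function theorem two solutions cannot merge at a nondegenerate one.

Take a pair with $t$ minimal. If $t=0$, B\'ezout's theorem gives $K\le(DB)^{2mn}$. We show that $t>0$ is impossible.

Put $h=q+tv$, so that $\|h-q_0\|\le\kappa\|v\|$, and fix $K$ solutions for $h$ with $\Delta\ge\eta$. From those with $\Delta=\eta$, form a chain for $(P,\eta)$, possibly empty, which cannot be extended. Its length is less than $R$. Let $Z$ be its support. By Lemma~\ref{lem:interpolation}, there is a polynomial $p\equiv v\bmod\cI_Z$ with $\deg p\le B$ and $\|p\|\le\kappa\|v\|$; if $Z=\varnothing$, take $p=0$.

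For small $\tau>0$, the pair $(q+\tau p,t-\tau)$ satisfies \eqref{eq:cone}. Its function $h_\tau=h+\tau(p-v)$ has the same $k$-jets on $Z$ as $h$. Each of our solutions $x$ continues uniquely to a nearby solution $x(\tau)$ for $h_\tau$. We claim that $\Delta\ge\eta$ there, which contradicts the minimality of $t$.

The claim is clear if $\Delta>\eta$ at $x$. It is also clear if all $x_i$ lie in $Z$, since then $x(\tau)=x$ and the jets do not change.

In the remaining case, put $S=\{i:x_i\notin Z\}$ and $y=jh(x)\in V$. By nondegeneracy, some $2m|S|$ of the equations, say $P'$, have invertible Jacobian with respect to $x_S$. So
\[
V'=\{y'_S:P'(y'_S,y_{S^c})=0\}
\]
is near $y_S$ a real analytic manifold of dimension $2\ell|S|$. It contains the fiber of $V$ over $y_{S^c}$. As the chain cannot be extended, $y$ is not $S$-atypical, so this fiber has the same local dimension as $V'$. By the identity theorem, the two coincide near $y_S$.

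Now keep $x_{S^c}$ fixed, and solve the equations $P'$ for $h_\tau$ in the unknowns $x_S$ by the implicit function theorem. The jets at $x_{S^c}$ are still $y_{S^c}$, so the resulting tuple of jets lies in $V$. Hence this solution is $x(\tau)$, and $\Delta=\eta$ there.
\end{proof}

\subsection{Proof of the B\'ezout bound}
We use two estimates from semialgebraic geometry. The first is effective quantifier elimination \cite[Theorem 14.16]{BPR}. A prenex formula with $\omega$ quantifier blocks, $e$ variables, and $s$ polynomials of degree at most $d$ has a quantifier-free equivalent in which the number and degrees of the polynomials are at most $(2sd)^{\poly_\omega(e)}$. If the input has integer coefficients then so does the output, and bit sizes grow by at most the same factor. If the set so defined has empty interior, then the product of the non-zero output polynomials vanishes on it.

The second is a form of Vitushkin's estimate; see \cite{YC}.

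\begin{lemma}\label{lem:tube}
Let $Y\subset\R^e$ be the zero set of a non-zero polynomial of degree at most $d$, and let $0<r\le1\le A$. The points of $[-A,A]^e$ within distance $r$ of $Y$ form a set of volume at most $(C_0Ad)^er$, where $C_0$ is an absolute constant.
\end{lemma}
\begin{proof}
Cover $[-2A,2A]^e$ by a grid of mesh $r$ with no vertex on $Y$. In each cube meeting $Y$, choose a face of least dimension meeting $Y$. This face contains a whole connected component of the intersection of $Y$ with its affine span.

There are at most $2^e(7A/r)^{e-1}$ such spans. By Milnor's bound, each meets $Y$ in at most $(2d)^e$ components, and a face belongs to at most $2^e$ cubes. Each cube contributes volume at most $(3r)^e$.
\end{proof}

\begin{lemma}\label{lem:dimension}
Let $B\ge2$, let $\Lambda$ be a set of at most $\ell nR$ exponents of degree at most $B$, and let $q$ be a polynomial of degree at most $B$. Let $\Sigma\subset\C^\Lambda$ be the set of $c$ for which $q+\sum_\Lambda c_\alpha z^\alpha$ has a chain of length $R$, with a support $Z$ such that the monomials of $\Lambda$ form a basis of $\cH/\cI_Z$. Then
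\[
\dim\Sigma\le2|\Lambda|+M+1-R .
\]
Moreover, any coordinate projection of $\Sigma$ with empty interior lies in a hypersurface of degree at most $B^{\poly(R,D)}$.
\end{lemma}
\begin{proof}
There are $e^{\poly(R)}$ patterns of coincidences among the points $x_i^\nu$, and we may fix one. The pair $(P,\eta)$ ranges over a set of dimension $M+1$.

Given this pair and the jets at $x^1,\dots,x^{\nu-1}$, the new jets at $x^\nu$ lie in a specified fiber of $V$, at a point of local dimension less than $2\ell|S_\nu|$. Such points form a semialgebraic set of dimension at most $2\ell|S_\nu|-1$. So the tuples of jets on $Z$ arising from chains form a set of dimension at most $M+1+2\ell|Z|-R$. By the basis condition, $|\Lambda|=\ell|Z|$ and $c$ is a semialgebraic function of this tuple. This proves the first claim.

A semialgebraic set has local dimension less than $d$ at a point exactly when, in some ball around the point, none of its coordinate projections to $\R^d$ has interior. So atypicality is expressed by a formula with boundedly many quantifiers, and the basis condition is the non-vanishing of a determinant. Merge the corresponding quantifier blocks of the $R$ atypicality conditions. The projection is then defined by a formula with boundedly many blocks, $\poly(R,D)$ variables and polynomials, and degrees at most $B\cdot\poly(R,D)$. Quantifier elimination gives the second claim.
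\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bezout}]
Almost surely, $|c_\alpha|\le A\rho^{|\alpha|}$ for all $\alpha$ and some integer $A\ge1$. We fix $A$, work on this event, and allow our bounds to depend on $A$. Put
\[
\eps=\frac1{8\ell n},\qquad R=2\lceil M+2+4C_\eps\rceil=\poly(D).
\]
For an integer $B\ge\max(b,2)$ to be chosen, write $f=q_0+v$, where $q_0$ is the Taylor polynomial of degree $B$. Then $\|v\|\le A'\rho^{B/2}$, with $A'$ independent of $B$. Put $r=\kappa^2A'\rho^{B/2}$.

Suppose that the hypothesis of Lemma~\ref{lem:deformation} fails, so that some $h$ with $\|h-q_0\|\le\kappa\|v\|$ has a chain of length $R$. Apply Lemma~\ref{lem:interpolation} to its support $Z$. We obtain a set $\Lambda$, and a polynomial $p\equiv h-q_0\bmod\cI_Z$ supported on $\Lambda$, with $\|p\|\le r$. The polynomial $q_0+p$ has the same chain as $h$.

Form the set $\Sigma$ of Lemma~\ref{lem:dimension}, taking for $q$ the terms of $q_0$ outside $\Lambda$. Let $\Sigma'$ be its projection to $\C^{\Lambda\setminus E}$. We have shown that
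\begin{equation}\label{eq:near}
\operatorname{dist}\big((c_\alpha)_{\alpha\in\Lambda\setminus E},\Sigma'\big)\le r .
\end{equation}
Since $|\Lambda|\le\ell nR$, we have $2|\Lambda\cap E|\le R/2+4C_\eps$. Therefore
\[
\dim\Sigma'\le2|\Lambda\setminus E|+M+1+4C_\eps-R/2<2|\Lambda\setminus E| ,
\]
and $\Sigma'$ lies in a hypersurface of degree at most $B^{\poly(D)}$.

Now fix one of the $e^{\poly(D)}$ possible sets $\Lambda$, and condition on the coefficients outside $\Lambda$. This determines $\Sigma'$. The exponents in $\Lambda$ have degree at most $b=\poly(D)$, so the vector $(c_\alpha)_{\alpha\in\Lambda\setminus E}$ has density at most $e^{\poly(D)}$. By Lemma~\ref{lem:tube}, provided $r\le1$, the probability that \eqref{eq:near} holds on our event is at most $B^{\poly(D)}r$.

Summing over $\Lambda$, the hypothesis of Lemma~\ref{lem:deformation} fails with probability at most
\[
B^{\poly(D)}\rho^{B/2},
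\]
where the exponent $\poly(D)$ does not depend on $B$. We may therefore choose $B=\poly(D)$ so that $r\le1$ and this probability is at most $2^{-D}$. By the Borel--Cantelli lemma, Lemma~\ref{lem:deformation} almost surely applies for all large $D$, and gives the bound $(DB)^{2mn}$. A bound for one degree also covers all smaller degrees.
\end{proof}

\section{Analytic generation and point counting}\label{sec:ag}

Let $\mathcal T$ be sharply o-minimal with sharp cell decomposition. Carmon associates to it a filtered reduct $\mathcal T^{\mathrm{a.g.}}$. We use two of its properties.
\begin{itemize}
\item It is sharply o-minimal, has sharp cell decomposition, and is analytically generated \cite[Corollary 3.5]{Car}.
\item Suppose $g$ is holomorphic on a polydisc centered at $0$, has real Taylor coefficients, and is definable in $\mathcal T$. Then its restriction to any relatively compact concentric polydisc is definable in $\mathcal T^{\mathrm{a.g.}}$ \cite[Proposition 2.10]{Car}.
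\end{itemize}

\begin{proof}[Proof of Theorem~\ref{A}]
Equip $\cS$ with the filtration of Corollary~\ref{cor:sharp}. Let $f$ be one of the $f_i$, or the complex exponential, and let $a$ be a point of its domain. Near $0$, the function $g(z)=f(a+z)$ is definable in $\cS$, and so is $g^*(z)=\overline{g(\bar z)}$.

The functions $(g+g^*)/2$ and $(g-g^*)/2i$ have real coefficients. Hence $f$ is definable in $\cS^{\mathrm{a.g.}}$ near $a$. By compactness, every generator of $\cS$ is definable in $\cS^{\mathrm{a.g.}}$. The two structures thus have the same sets, and the filtration of $\cS^{\mathrm{a.g.}}$ is the one required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
The first statement holds in every analytically generated sharply o-minimal structure with sharp cell decomposition \cite[Theorem B]{Car}. The second holds whenever such a structure contains $\exp|_{[0,1]}$, by the two main theorems of \cite[Section 1.2]{BCN2}. Theorem~\ref{A} verifies these hypotheses.
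\end{proof}

\begin{remark}\label{rem:real}
For a single function $f$, these deductions use only the bounds of Theorem~\ref{thm:bezout}. The bounds pass from $f$ to $(f+f^*)/2$, by adding the conjugate points as unknowns. So the conclusions also hold for a series with independent real coefficients whose densities on $\R$ satisfy the same estimate: take an independent copy as the imaginary part.
\end{remark}

\section{Prescribed coefficients}\label{sec:prescribed}

\begin{proof}[Proof of Theorem~\ref{C}]
Put $N_j=2^{2^j}$ and $E=\{(i,2^j):j\ge1,\ i<N_j\}$. The rows of a lower set $L\subset\N^2$ have non-increasing lengths, so row $2^j$ has at most $2^{-j}|L|$ points. Hence, for every $j_0$,
\[
|E\cap L|\le2^{-j_0}|L|+\sum_{j\le j_0}N_j ,
\]
and $E$ is thin. Take $c_\alpha=0$ on $E$, and take the other $c_\alpha$ independent and uniform in the disc of radius $1/|\alpha|!$. This defines an admissible entire function $f(z,w)$, so Theorems~\ref{A} and~\ref{B} apply.

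Almost surely, $\partial_w^{2^j}f(z,0)$ has a zero of order exactly $N_j$ at the origin. In any fixed disc around the origin, it therefore takes some value on a finite set of at least $N_j$ points. In a structure with sharp derivatives defining $f$ near $0$, this set would have bounded format and degree $\poly(2^j)$. Projecting it injectively to a line would give $N_j\le\poly(2^j)$, which is false.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
Let $g$ have independent coefficients, uniform in the unit disc. Then $f_1=u+g$ and $f_2=-g$ are both admissible.

Next put $E=\{(\alpha,|\alpha|):\alpha\in\N^m\}\subset\N^{m+1}$. A lower set $L$ containing $(\alpha,|\alpha|)$ contains the $|\alpha|+1$ points $(\alpha,l)$ with $l\le|\alpha|$. So at most $|L|/j$ points of $E\cap L$ have $|\alpha|\ge j$, and $E$ is thin.

Let $f_3(z,w)$ be the sum of $u(wz)$ and a series supported off $E$, with independent coefficients uniform in the unit disc. It is admissible, and the constant Laurent coefficient of $f_3(z/w,w)$ in $w$ is $u(z)$.

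For the last assertion, take $u=\sum z^{\omega_j}$ with $\omega_1=1$ and $\omega_{j+1}=2^{\omega_j}$, as in \cite{BNZ1}. Near $0$, its graph meets a small translate of the graph of its Taylor polynomial of degree $\omega_j$ in a finite set of at least $\omega_{j+1}$ points. So no sharply o-minimal structure defines $u$ near $0$.
\end{proof}

\begin{remark}
In Theorem~\ref{A}, density zero cannot be relaxed to small positive density. For $E=q\N$, the part of $f$ supported on $E$ is the average of $f(\zeta z)$ over the $q$-th roots of unity $\zeta$. It is therefore definable, and it could be prescribed to be $\sum z^{q\omega_j}$.
\end{remark}

Finally, rapid decay can take the place of randomness. Wilkie's Liouville functions \cite{Wi2} use the same idea qualitatively.

\begin{proposition}\label{prop:explicit}
The conclusions of Theorems~\ref{A} and~\ref{B} hold for $\RE(g)$, where $g(z)=\sum_{j\ge0}2^{-2^{4^j}}z^j$.
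\end{proposition}
\begin{proof}
Let $a_j=2^{-2^{2^j}}$, so that $a_{j+1}=a_j^{2^{2^j}}$. By Remark~\ref{rem:real}, it suffices to prove the bounds of Theorem~\ref{thm:bezout}, with $\rho=1/2$, for
\[
f(z)=\sum_j(a_{2j}+ia_{2j+1})(sz)^j
\]
and each positive integer $s$. Let $D$ be large, put $R=2M+4$ and $B=\max(b,R)$, and write $f=q_0+v$ as before. Give polynomials of degree at most $B$ the real coordinates in which $q_0=(a_0,\dots,a_{2B+1})$.

By Lemmas~\ref{lem:interpolation} and~\ref{lem:dimension}, the polynomials having a chain of length $R$ form a set $\Sigma$ of codimension at least $M+3$. Forget the first $M+2$ coordinates. Quantifier elimination, applied as in Lemma~\ref{lem:dimension}, gives a non-zero integer polynomial $Q$ in the remaining coordinates which vanishes on $\Sigma$. Its degree and bit size are at most $e^{\poly(D)}$.

For the remaining indices $j\ge M+2>D$, the exponent $2^{2^j}$ exceeds any fixed bound $e^{\poly(D)}$. Order the monomials of $Q$ lexicographically, starting with the last variable. At $q_0$, each monomial other than the least one is smaller than it by a factor of at least $a_{M+2}^{-1/2}$. So the least monomial dominates the sum, and $|Q(q_0)|\ge a_{2B+1}^{\exp\poly(D)}$.

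Bounding the gradient of $Q$ gives a lower bound of the same form for $\operatorname{dist}(q_0,\Sigma)$. For large $D$ this exceeds
\[
\kappa^2\|v\|\le2\kappa^2s^{B+1}a_{2B+2}.
\]
But if some $h$ with $\|h-q_0\|\le\kappa\|v\|$ had a chain of length $R$, interpolating $h-q_0$ on its support would give $\operatorname{dist}(q_0,\Sigma)\le\kappa^2\|v\|$. Hence Lemma~\ref{lem:deformation} applies.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{BDD} L.~Barbet, M.~Dambrine, and A.~Daniilidis. The Morse--Sard theorem for Clarke critical values. \emph{Adv. Math.} 242, 2013.
\bibitem{BPR} S.~Basu, R.~Pollack, and M.-F.~Roy. \emph{Algorithms in real algebraic geometry}. Second edition, Springer, 2006.
\bibitem{BCN1} G.~Binyamini, O.~Carmon, and D.~Novikov. Complex cells in sharply o-minimal structures. arXiv:2603.25380, 2026.
\bibitem{BCN2} G.~Binyamini, O.~Carmon, and D.~Novikov. Logarithmic--exponential preparation in sharply o-minimal structures. arXiv:2609.20668, 2026.
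\bibitem{BN} G.~Binyamini and D.~Novikov. Tameness in geometry and arithmetic: beyond o-minimality. In \emph{Proceedings of the ICM 2022}, vol.~3, 1440--1461. EMS Press, 2023.
\bibitem{BNZ1} G.~Binyamini, D.~Novikov, and B.~Zak. Sharply o-minimal structures and sharp cellular decomposition. arXiv:2209.10972, 2022.
\bibitem{BNZ2} G.~Binyamini, D.~Novikov, and B.~Zak. Wilkie's conjecture for Pfaffian structures. \emph{Ann. of Math.} 199:795--821, 2024. Numbering as in arXiv:2202.05305.
\bibitem{Car} O.~Carmon. Analytically generated sharply o-minimal structures. arXiv:2604.06144, 2026.
\bibitem{Cl} F.~H.~Clarke. \emph{Optimization and nonsmooth analysis}. Wiley, 1983.
\bibitem{CY} G.~Comte and Y.~Yomdin. Zeroes and rational points of analytic functions. \emph{Ann. Inst. Fourier} 68, 2018.
\bibitem{CS} M.~Cornalba and B.~Shiffman. A counterexample to the ``transcendental Bezout problem''. \emph{Ann. of Math.} 96, 1972.
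\bibitem{GY} A.~Grigoriev and S.~Yakovenko. Topology of generic multijet preimages and blow-up via Newton interpolation. \emph{J. Differential Equations} 150, 1998.
\bibitem{Kh} A.~G.~Khovanskii. \emph{Fewnomials}. American Mathematical Society, 1991.
\bibitem{LG} O.~Le~Gal. A generic condition implying o-minimality for restricted $C^\infty$-functions. \emph{Ann. Fac. Sci. Toulouse Math.} 19, 2010.
\bibitem{Ly} R.~Lyons. Determinantal probability measures. \emph{Publ. Math. IH\'ES} 98, 2003.
\bibitem{Ra} A.~Rainer. B\'ezout bounds and rational points on quasianalytic graphs. arXiv:2610.21725, 2026.
\bibitem{RSW} J.-P.~Rolin, P.~Speissegger, and A.~J.~Wilkie. Quasianalytic Denjoy--Carleman classes and o-minimality. \emph{J. Amer. Math. Soc.} 16, 2003.
\bibitem{Wi1} A.~J.~Wilkie. A theorem of the complement and some new o-minimal structures. \emph{Selecta Math.} 5, 1999.
\bibitem{Wi2} A.~J.~Wilkie. Liouville functions. In \emph{Logic Colloquium 2000}, Lecture Notes in Logic 19, 2005.
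\bibitem{YC} Y.~Yomdin and G.~Comte. \emph{Tame geometry with application in smooth analysis}. Lecture Notes in Mathematics 1834, Springer, 2004.
\bibitem{Zi} B.~Zilber. A theory of a generic function with derivations. In \emph{Logic and algebra}, Contemporary Mathematics 302, 2002.
\end{thebibliography}

\end{document}
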